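\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Och}{\Omega^{\mathrm{ch}}}
\newcommand{\dv}{\operatorname{div}}
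\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lb}[2]{[{#1}\,{}_\lambda\,{#2}]}
\newcommand{\gb}{\mathsf{b}}
\newcommand{\gc}{\mathsf{c}}
\newcommand{\gj}{\mathsf{j}}
\allowdisplaybreaks

\title[Einstein equations and the chiral de Rham complex]{The Einstein equations in the\\ chiral de Rham complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The chiral de Rham complex of a Riemannian manifold carries an $N=1$ superconformal structure, which is expected to split into commuting left- and right-moving halves when the metric is Ricci-flat. Such splittings have been constructed under special holonomy assumptions. We construct one for every Ricci-flat metric, in any signature, and prove a converse. More generally, a generalized metric and a divergence on a Courant algebroid determine two global sections whose operator product is given exactly by the generalized Ricci tensors. As an application, we compute the half-twist of the chiral de Rham complex of a string algebroid over a complex manifold.
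\end{abstract}

\maketitle

\setlength{\parskip}{5pt}
\setlength{\parindent}{0pt}

\section{Introduction}\label{sec:intro}

String theory derives the Einstein equations from a symmetry requirement. A two-dimensional sigma model with target $(M,g)$ is conformally invariant, to first order in perturbation theory, when $g$ is Ricci-flat \cite{CFMP}. For the supersymmetric model, conformal invariance means the existence of two commuting Neveu--Schwarz algebras, one for each direction of propagation. Vertex algebras give a setting in which this becomes a precise mathematical statement.

The relevant object is the chiral de Rham complex $\Och_M$, a sheaf of vertex algebras defined on any smooth manifold by Malikov, Schechtman and Vaintrob \cite{MSV}. Its construction was extended to an arbitrary Courant algebroid $E$ by Bressler \cite{Bressler} and Heluani \cite{Hel09}. Ben-Zvi, Heluani and Szczesny \cite{BHS} showed that a Riemannian metric gives a global Neveu--Schwarz vector $G$ of $\Och_M$, with central charge $3\dim M$. Ekstrand, Heluani, K\"all\'en and Zabzine \cite{EHKZ1} interpreted $\Och_M$ as a formal Hamiltonian quantization of the sigma model. In their picture $G$ is the sum of the left- and right-moving supercurrents. It depends on the metric only through its volume density, and the dynamics is contained in the decomposition
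\begin{equation}\label{eq:split}
G=G_++G_-.
\end{equation}

The problem addressed here is to decide which metrics give a decomposition \eqref{eq:split} into commuting Neveu--Schwarz vectors. Constructing two commuting superconformal structures is the first step of the programme in Heluani's survey of open questions \cite[\S1]{HelRev}. The second step is to take the BRST cohomology of one of them.

Commuting structures are known for Calabi--Yau and hyperk\"ahler manifolds \cite{Hel09,EHKZ2}, for generalized Calabi--Yau metric manifolds \cite{HZ2}, and for holonomy $\mathrm{G}_2$ \cite{RD}. The case of $\mathrm{Spin}(7)$ is stated as a conjecture in \cite{HelRev}. One of the two sectors has been constructed for solutions of the Hull--Strominger system by \'Alvarez-C\'onsul, De Arriba de La Hera and Garcia-Fernandez \cite{AAG}, and for some homogeneous $\mathrm{G}_2$-structures with torsion in \cite{DGG}. In all these works one starts with a parallel differential form and extracts the Neveu--Schwarz vector from its operator products. This gives no candidate for $G_\pm$ when the holonomy is generic, and to our knowledge the problem has remained open for a general Ricci-flat metric. We solve it below.

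Our construction has parallels with \cite{AAG}, whose F-term condition and frames we use in Section \ref{sec:twist}. In that paper, generators of supersymmetry are written in frames with constant pairings adapted to a generalized metric $E=V_+\oplus V_-$, and are corrected by a dilaton term. The failure of the superconformal relations is then identified with a curvature tensor, the $(2,0)$-part of the Bismut Ricci form. We work with orthonormal frames in place of isotropic ones, so that no complex structure is needed. The calculation becomes short once the free fermions of the frame are factored out, as in Goddard--Schwimmer \cite{GS}. The resulting formula for $G$ is a version with variable coefficients of the Kac--Todorov supercurrent \cite{KT}, and a chiral analogue of the generating Dirac operator of Alekseev--Xu \cite{AX}. The curvature appears in the form found by \v{S}evera and Valach \cite{SV}.

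There are close antecedents in physics. Adamo, Casali and Skinner \cite{ACS} obtained the supergravity equations as the exact anomaly of a curved $bc$-$\beta\gamma$ system. Their currents generate the constraint algebra of the ambitwistor string, with two nilpotent supercurrents, and do not give a decomposition \eqref{eq:split}. Deriving field equations from a doubled current algebra goes back to Siegel \cite{Siegel}, and the bosonic analogue of our problem is the subject of \cite{HSZ}, where higher-derivative corrections appear.

\subsection*{Outline and main results}

Let $E$ be a Courant algebroid over a connected manifold $M$. The sheaf $\Och_E$ has an odd derivation $S$ whose square is the translation operator $T$, and it contains a fermion $\psi_a$ for each section $a$ of $E$. We first show that the sections $G$ of weight $3/2$ with zero mode $S$ correspond bijectively to the divergence operators on $E$ (Proposition \ref{prop:G}).

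Fix a generalized metric $E=V_+\oplus V_-$. A tensor $r\in\Gamma(V_+^*\otimes V_-^*)$ defines a section $\widehat r$ of $\Och_E$, bilinear in the fermions of $V_+$ and $V_-$, and we call such sections \emph{mixed}. A splitting \eqref{eq:split} is \emph{adapted} to the metric if $\lb{G_\pm}{\psi_a}$ is mixed for every section $a$ of $V_\mp$. In the sigma model, this says that each supersymmetry moves the fermions of the opposite chirality only through a connection term. Let $\Ric^\pm$ and $\cR^\pm$ be the generalized Ricci tensors and scalar curvatures, recalled in Section \ref{sec:geometry}. Our main result is the following (see Theorem \ref{thm:main}).

\begin{theorem}\label{thm:intro}
For every generalized metric and every divergence on $E$, the section $G$ has a unique adapted splitting $G=G_++G_-$, and
\[
\lb{G_+}{G_-}=\lambda\,\widehat{\Ric^+}+(\lambda+T)\,\widehat{\Ric^-}.
\]
The sections $G_+$ and $G_-$ commute if and only if $\Ric^+=\Ric^-=0$. In this case $\cR^\pm$ are constant, and $G_\pm$ are Neveu--Schwarz vectors with central charges
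\[
c_\pm=\tfrac32\rk V_\pm-3\cR^\pm.
\]
\end{theorem}

In particular, the adapted halves of the structure in \cite{BHS} commute exactly when $g$ is Ricci-flat, and each then has central charge $\frac32\dim M$ (Corollary \ref{cor:riem}). No assumption on the holonomy, signature, compactness or orientability is made. Unlike the beta function of the perturbative sigma model \cite{GVZ}, the obstruction has no terms of higher order in the curvature. The converse statement concerns adapted splittings; we do not classify arbitrary pairs of commuting Neveu--Schwarz vectors.

Theorem \ref{thm:intro} is proved in Section \ref{sec:NS}, with the central term computed in Appendix \ref{app:central}. In Section \ref{sec:twist} we use the splitting to carry out the second step of Heluani's programme for string algebroids over a complex manifold $X$. Under the F-term condition of \cite{AAG}, one component $Q$ of the zero mode of $G_+$ is a differential, and Theorem \ref{thm:twist} gives
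\[
H^\bullet\big(\Gamma(M,\Och_E),Q\big)\cong H^\bullet(X,\Och_\cE),
\]
where $\cE$ is the associated holomorphic Courant algebroid. A statement of this kind was predicted by Kapustin \cite{Kapustin} and Witten \cite{Witten}, and the half-twist was described in holomorphic terms by Heluani and Zabzine \cite{HZ2} in generalized K\"ahler geometry. Our result needs only one complex structure and allows a gauge bundle. It therefore covers all pluriclosed metrics and all the solutions of the Hull--Strominger system considered in \cite{AAG}. Section \ref{sec:examples} contains examples.

\section{Ricci-flat metrics on Courant algebroids}\label{sec:geometry}

\subsection{Background on Courant algebroids}

Throughout, $M$ is a connected smooth manifold. A \emph{Courant algebroid} over $M$ is a vector bundle $E$ with a non-degenerate symmetric pairing, an anchor $\pi\colon E\to TM$ and a bracket on sections, such that
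\begin{align*}
[a,[b,c]]&=[[a,b],c]+[b,[a,c]], & [a,fb]&=f[a,b]+\pi(a)(f)\,b,\\
\pi(a)\la b,c\ra&=\la[a,b],c\ra+\la b,[a,c]\ra, & [a,b]+[b,a]&=\cD\la a,b\ra.
\end{align*}
Here $\la\cD f,a\ra=\pi(a)(f)$. The axioms imply $\pi\cD=0$. We complexify all bundles without changing the notation, and functions are complex valued.

\begin{example}\label{ex:string}
Let $P\to M$ be a principal bundle for a compact group whose Lie algebra $\mathfrak k$ has a non-degenerate invariant form $(\cdot,\cdot)$. Let $A$ be a connection on $P$ and $H$ a three-form with $dH=(F_A\wedge F_A)$. The \emph{string algebroid} $E_{P,H,A}$ is $TM\oplus\ad P\oplus T^*M$, with the projection to $TM$ as anchor and
\begin{align*}
\la Y+r+\xi,Z+t+\eta\ra={}&\xi(Z)+\eta(Y)+2(r,t),\\
[Y+r+\xi,Z+t+\eta]={}&[Y,Z]-F_A(Y,Z)+d^A_Yt-d^A_Zr-[r,t]\\
&+L_Y\eta-\iota_Zd\xi+\iota_Z\iota_YH\\
&+2(d^Ar,t)+2(\iota_YF_A,t)-2(\iota_ZF_A,r).
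\end{align*}
This pairing is twice the one in \cite{AAG}. For the trivial group we obtain the exact Courant algebroid $E_H$ of a closed three-form.
\end{example}

\begin{definition}\label{def:metric}
A \emph{generalized metric} on $E$ is an orthogonal decomposition $E=V_+\oplus V_-$ with $\pi(V_+)=\pi(V_-)=TM$. A \emph{divergence} is a $\C$-linear map $\dv\colon\Gamma(E)\to C^\infty(M)$ with $\dv(fa)=f\dv a+\pi(a)(f)$.
\end{definition}

On a string algebroid, a metric $g$ of any signature gives the generalized metric
\begin{equation}\label{eq:Vg}
V_+=\{Y+gY\},\qquad V_-=\{Y-gY\}\oplus\ad P.
\end{equation}
A positive density $\upsilon$ gives the divergence $a\mapsto\upsilon^{-1}L_{\pi(a)}\upsilon$.

We denote the projections to $V_\pm$ by subscripts. For $a\in\Gamma(V_+)$ and $b\in\Gamma(V_-)$ we have $[a,b]=-[b,a]$. Hence $[b,a]_+$ is $C^\infty$-linear in $b$, and $[a,b]_-$ is $C^\infty$-linear in $a$.

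An \emph{adapted frame} is a local frame $\{e_\mu\}=\{e_i\}\cup\{e_\alpha\}$ of $E$ with $\la e_\mu,e_\nu\ra=\delta_{\mu\nu}$, where the $e_i$ span $V_+$ and the $e_\alpha$ span $V_-$. Such frames exist in every signature, since we work over $\C$. In formulae involving an adapted frame, the indices $i,j,k$ refer to $V_+$, the indices $\alpha,\beta$ to $V_-$, and $\mu,\nu,\kappa$ to all of $E$. By the axioms, the functions
\[
c_{\mu\nu\kappa}=\la[e_\mu,e_\nu],e_\kappa\ra
\]
are totally skew-symmetric.

\subsection{Ricci tensors and scalar curvatures}

We use the following expressions from \cite[\S\S3--4]{SV}. For the approach through generalized connections, see \cite{GF1,GF2}.

\begin{definition}\label{def:ricci}
Fix a generalized metric and a divergence. For $a\in\Gamma(V_+)$ and $b\in\Gamma(V_-)$, set
\begin{align*}
\Ric^+(a,b)&=\dv[b,a]_+-\pi(b)(\dv a)-\tr_{V_+}[[\,\cdot\,,b]_-,a]_+,\\
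\Ric^-(a,b)&=\dv[a,b]_--\pi(a)(\dv b)-\tr_{V_-}[[\,\cdot\,,a]_+,b]_-.
\end{align*}
We say that $(V_+,\dv)$ is \emph{Ricci-flat} if both vanish. In an adapted frame, set
\[
\cR^+=\sum_i\big((\dv e_i)^2+2\pi(e_i)(\dv e_i)\big)-\frac16\sum_{i,j,k}c_{ijk}^2-\frac12\sum_{i,j,\alpha}c_{ij\alpha}^2,
\]
and define $\cR^-$ by exchanging $V_+$ and $V_-$.
\end{definition}

It is shown in \cite{SV} that $\Ric^\pm$ are tensors, that $\cR^\pm$ do not depend on the frame, and that $\Ric^+=\Ric^-$ when the divergence comes from a density. In the exact case these quantities are classical. Write $\operatorname{Rc}$ and $R$ for the Ricci and scalar curvatures of $g$, and put $H^2_{ij}=H_{ikl}H_j{}^{kl}$, $|H|^2=H_{ijk}H^{ijk}$ and $\Delta=\tr_g\nabla d$.

\begin{proposition}[{\cite[\S\S3--4]{SV}}]\label{prop:classical}
Endow $E_H$ with the generalized metric \eqref{eq:Vg} and the divergence of the density $e^{-2\phi}\mathrm{vol}_g$. This pair is Ricci-flat if and only if
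\begin{equation}\label{eq:einstein}
\operatorname{Rc}-\tfrac14H^2+2\nabla d\phi=0,\qquad d^*(e^{-2\phi}H)=0.
\end{equation}
Moreover $\cR^\pm=\mp\frac12\mathfrak s$, where
\[
\mathfrak s=R-\tfrac1{12}|H|^2+4\Delta\phi-4|d\phi|^2.
\]
\end{proposition}

The formula for $\cR^-$ follows from that for $\cR^+$ on replacing $g$ by $-g$.

\section{Commuting $N=1$ superconformal structures}\label{sec:NS}

\subsection{Background on SUSY vertex algebras}

A \emph{SUSY vertex algebra} is a vertex superalgebra with an odd derivation $S$ of all the products $x_{(n)}y$, such that $S^2=T$ \cite{HK}. We work with the ordinary $\lambda$-bracket $\lb{x}{y}=\sum_{n\geq0}\frac{\lambda^n}{n!}x_{(n)}y$, and say that $x$ and $y$ \emph{commute} if it vanishes. Brackets of operators are supercommutators. We use without comment the identities
\begin{gather*}
[x_{(m)},y_{(n)}]=\sum_{j\geq0}\binom mj(x_{(j)}y)_{(m+n-j)},\qquad (Tx)_{(n)}=[T,x_{(n)}]=-nx_{(n-1)},\\
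\lb{x}{y}=-(-1)^{|x||y|}[y\,{}_{-\lambda-T}\,x].
\end{gather*}

\begin{definition}
An odd element $N$ is a \emph{Neveu--Schwarz vector} with central charge $c\in\C$ if $N$ and $L=\frac12SN$ satisfy
\[
\lb{N}{N}=2L+\frac c3\lambda^2,\quad \lb{L}{N}=\Big(T+\frac32\lambda\Big)N,\quad \lb{L}{L}=(T+2\lambda)L+\frac c{12}\lambda^3.
\]
\end{definition}

The next statement is the description of the chiral de Rham complex in \cite[\S4.2]{AAG}, written in components and with our normalization of the pairing.

\begin{proposition}[\cite{Hel09,HZ1}]\label{prop:CDR}
There is a universal sheaf $\Och_E$ of SUSY vertex algebras generated by even sections $f\in C^\infty$ and odd sections $\psi_a$, depending $\C$-linearly on $f$ and on $a\in\Gamma(E)$, subject to
\begin{gather*}
1=|0\ra,\qquad f_{(-1)}f'=ff',\qquad f_{(-1)}\psi_a=\psi_{fa},\qquad Sf=\psi_{\cD f},\\
\lb{f}{f'}=\lb{\psi_a}{f}=0,\qquad\lb{\psi_a}{\psi_b}=\la a,b\ra,\\
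\lb{S\psi_a}{f}=\pi(a)(f),\qquad\lb{S\psi_a}{\psi_b}=\psi_{[a,b]}.
\end{gather*}
Functions and sections of $E$ embed in $\Och_E$. For the exact Courant algebroid with $H=0$, this sheaf is $\Och_M$.
\end{proposition}

Skew-symmetry and an application of $S$ give
\begin{equation}\label{eq:derived}
\lb{\psi_b}{S\psi_a}=-\psi_{[a,b]},\qquad \lb{S\psi_a}{S\psi_b}=S\psi_{[a,b]}+\lambda\la a,b\ra.
\end{equation}
Thus $f$, $\psi_a$ and $S\psi_a$ close under the $\lambda$-bracket, and they strongly generate each stalk. Giving them \emph{weights} $0$, $\frac12$ and $1$ defines a grading by $\frac12\Z_{\geq0}$, with the odd elements in non-integer weight. The sections of weight $0$ are the functions, and those of weight $\frac12$ are the $\psi_a$. By $\Gamma(M,\Och_E)$ we mean the direct sum of the spaces of global sections of each weight.

\subsection{Local generators}\label{sec:local}

Fix a generalized metric, a point $x\in M$ and an adapted frame near $x$. We work in the stalk $\cA=\Och_{E,x}$ and write $\psi_\mu=\psi_{e_\mu}$. The $\psi_\mu$ generate an algebra $\cF$ of free fermions. Let $\cB\subset\cA$ be its commutant, which contains the functions.

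\begin{lemma}\label{lem:factor}
The normally ordered product is an isomorphism of vertex algebras $\cF\otimes\cB\cong\cA$. The algebra $\cB$ is generated by the functions and the elements
\begin{equation}\label{eq:B}
B_\mu=S\psi_\mu+\frac12\sum_{\nu,\kappa}c_{\mu\nu\kappa}\,\psi_\nu\psi_\kappa.
\end{equation}
In particular, all the weights of $\cB$ are integers.
\end{lemma}

\begin{proof}
The first assertion is the decoupling of free fermions \cite{GS}. The modes $\psi_{\mu(n)}$ satisfy the Clifford relations, and each vector is killed by almost all those with $n\geq0$. Hence $\cA$ is the tensor product of the Fock module $\cF$ with the joint kernel of the modes with $n\geq0$, which is $\cB$.

By \eqref{eq:derived} we have $\lb{\psi_\nu}{S\psi_\mu}=-\sum_\kappa c_{\mu\nu\kappa}\psi_\kappa$, so $B_\mu\in\cB$. Let $\cB'$ be the subalgebra generated by the functions and the $B_\mu$. Then $\cF\otimes\cB'$ contains every $f$, $\psi_a$ and $S\psi_\mu$, and therefore every $S\psi_a$ by the Leibniz rule. So $\cF\otimes\cB'=\cA$ and $\cB'=\cB$.
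\end{proof}

Here and below, an expression such as $y\,\psi_\nu\psi_\kappa$ with $y\in\cB$ stands for $(\psi_{\nu(-1)}\psi_\kappa)\otimes y$. Products are computed from
\begin{equation}\label{eq:tensor}
(v\otimes y)_{(n)}=\sum_{p+q=n-1}v_{(p)}\otimes y_{(q)}.
\end{equation}
Let $\sigma$ be the involutive automorphism of $\cA$ defined by
\[
\sigma\psi_i=\psi_i,\qquad\sigma\psi_\alpha=-\psi_\alpha,\qquad\sigma|_\cB=\mathrm{id}.
\]
We call its eigenvectors \emph{invariant} and \emph{anti-invariant}. It commutes with $T$, but in general not with $S$.

\begin{lemma}\label{lem:rigid}
Suppose that $Y\in\cA$ has non-integer weight or is anti-invariant. If $Y$ commutes with all the $\psi_\mu$, or if $TY=0$, then $Y=0$.
\end{lemma}

\begin{proof}
If $TY=0$ then $\lambda\lb{Y}{\psi_\mu}=0$. So in both cases $Y\in\cB$, and we apply Lemma \ref{lem:factor}.
\end{proof}

In weight one we have
\begin{equation}\label{eq:weightone}
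\cA_1=\cB_1\oplus\bigoplus_{\mu<\nu}C^\infty_x\,\psi_\mu\psi_\nu,
\end{equation}
and the coefficient of $\psi_\mu\psi_\nu$ in $Y$ is $\psi_{\nu(0)}\psi_{\mu(0)}Y$. For $a=\sum a_ie_i$ and $b=\sum b_\alpha e_\alpha$, formula \eqref{eq:tensor} gives $\psi_{a(-1)}\psi_b=\sum a_ib_\alpha\psi_i\psi_\alpha$. Hence $a\otimes b\mapsto\psi_{a(-1)}\psi_b$ embeds the sections of $V_+\otimes V_-\cong V_+^*\otimes V_-^*$ in $\Och_E$, independently of the frame. It sends a bilinear form $r$ to
\[
\widehat r=\sum_{i,\alpha}r(e_i,e_\alpha)\,\psi_i\psi_\alpha.
\]
We call these sections \emph{mixed}. By \eqref{eq:weightone}, their germs are exactly the anti-invariant elements of weight one. For $a\in\Gamma(V_+)$ and $b\in\Gamma(V_-)$,
\begin{equation}\label{eq:read}
\psi_{b(0)}\,\widehat r_{(0)}\psi_a=-r(a,b),\qquad \psi_{a(0)}\,\widehat r_{(0)}\psi_b=r(a,b).
\end{equation}

The following two lemmas will replace most of the operator product calculations.

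\begin{lemma}\label{lem:exact}
Let $Y\in\cA$ be anti-invariant of weight two, with $Y_{(0)}=0$. Then $Y=T\widehat r$ for some $r$.
\end{lemma}

\begin{proof}
For reasons of weight, $\lb{Y}{\psi_\mu}=\lambda\sum_\nu m_{\mu\nu}\psi_\nu$ with functions $m_{\mu\nu}$. Anti-invariance gives $m_{ij}=m_{\alpha\beta}=0$. Since $Y_{(0)}=0$, we have $[Y_{(1)},\psi_{\mu(0)}]=(Y_{(1)}\psi_\mu)_{(0)}$. Applied to $\psi_\nu$, this reads $-m_{\nu\mu}=m_{\mu\nu}$. Define $r(e_i,e_\alpha)=m_{i\alpha}$. By \eqref{eq:read}, $Y-T\widehat r$ commutes with every $\psi_\mu$, so it vanishes by Lemma \ref{lem:rigid}.
\end{proof}

\begin{lemma}\label{lem:NS}
Let $N\in\cA$ have weight $\frac32$. Suppose that $N_{(0)}N=SN$ and that $N_{(2)}N=\frac23c$ is constant. Then $N$ is a Neveu--Schwarz vector with central charge $c$.
\end{lemma}

\begin{proof}
Set $L=\frac12SN$. Skew-symmetry gives $N_{(1)}N=\frac12T(N_{(2)}N)=0$, which proves the first relation. Applying $S$ to it, we obtain
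\[
2\lb{L}{N}+2[L\,{}_{-\lambda-T}\,N]=TN.
\]
Write $\lb{L}{N}=Y_0+\lambda Y_1+\lambda^2Y_2$; higher terms would have negative weight. Then $Y_2=0$ and $4Y_0-2TY_1=TN$. From $L_{(0)}=N_{(0)}^2$ we also get $Y_0=2N_{(0)}L=2(TY_1-Y_0)$. Hence $Y_0=TN$ and $T(Y_1-\frac32N)=0$, and Lemma \ref{lem:rigid} gives the second relation. The third follows by applying $S$ to the second.
\end{proof}

\subsection{Global generators}

A \emph{supercurrent} is a global section $G$ of $\Och_E$ of weight $\frac32$ such that $G_{(0)}=S$.

\begin{proposition}\label{prop:G}
The formula $\dv a=G_{(1)}\psi_a$ is a bijection between supercurrents and divergences. In an adapted frame, the supercurrent of $\dv$ is
\begin{equation}\label{eq:G}
G=\sum_\mu B_\mu\psi_\mu-\frac16\sum_{\mu,\nu,\kappa}c_{\mu\nu\kappa}\,\psi_\mu\psi_\nu\psi_\kappa-T\psi_u,\qquad u=\sum_\mu(\dv e_\mu)\,e_\mu.
\end{equation}
\end{proposition}

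\begin{proof}
A supercurrent satisfies $[G_{(1)},f_{(-1)}]=(Sf)_{(0)}$. Applied to $\psi_a$, this is the Leibniz rule for $\dv$. Moreover
\begin{equation}\label{eq:Gpsi}
\lb{G}{\psi_a}=S\psi_a+\lambda\dv a,
\end{equation}
so $\dv$ determines each germ of $G$, by Lemma \ref{lem:rigid}. It is therefore enough to prove existence locally.

Let $G^\circ$ consist of the first two terms of \eqref{eq:G}. By \eqref{eq:B}, $\lb{\psi_\mu}{G^\circ}=S\psi_\mu$, and hence $\lb{G^\circ}{\psi_\mu}=S\psi_\mu$. The derivation $G^\circ_{(0)}-S$ thus kills $\cF$, and so it preserves $\cB$. It raises weights by $\frac12$, so it also kills $\cB$, by Lemma \ref{lem:factor}. This proves $G_{(0)}=G^\circ_{(0)}=S$. Finally, let $a=\sum a_\mu e_\mu$. Since $B_{\mu(0)}f=\pi(e_\mu)(f)$, formula \eqref{eq:tensor} gives
\[
G_{(1)}\psi_a=\sum_\mu\pi(e_\mu)(a_\mu)+\la u,a\ra=\dv a.\qedhere
\]
\end{proof}

\begin{definition}\label{def:adapted}
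A splitting $G=G_++G_-$ of a supercurrent into sections of weight $\frac32$ is \emph{adapted} to the generalized metric if, for all local sections $a$ of $V_+$ and $b$ of $V_-$, the brackets $\lb{G_+}{\psi_b}$ and $\lb{G_-}{\psi_a}$ are mixed sections independent of $\lambda$.
\end{definition}

\begin{proposition}\label{prop:split}
Every supercurrent has a unique adapted splitting. In any adapted frame $G_\pm=\frac12(G\pm\sigma G)$, that is,
\begin{equation}\label{eq:Gplus}
G_+=\sum_iB_i\psi_i-\frac16\sum_{i,j,k}c_{ijk}\,\psi_i\psi_j\psi_k-\frac12\sum_{i,\alpha,\beta}c_{i\alpha\beta}\,\psi_i\psi_\alpha\psi_\beta-T\psi_{u_+},
\end{equation}
and $G_-$ is obtained by exchanging $V_+$ and $V_-$. For $a\in\Gamma(V_+)$ and $b\in\Gamma(V_-)$,
\begin{gather}
G_{\pm(0)}f=\psi_{(\cD f)_\pm},\qquad G_{+(1)}\psi_a=\dv a,\qquad G_{-(1)}\psi_b=\dv b,\label{eq:easy}\\
\begin{aligned}
\lb{G_+}{\psi_b}&=U_b:=\sum_{i,\alpha}\la[e_i,b],e_\alpha\ra\,\psi_i\psi_\alpha,\\
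\lb{G_-}{\psi_a}&=W_a:=\sum_{i,\alpha}\la[e_\alpha,a],e_i\ra\,\psi_\alpha\psi_i.
\end{aligned}\label{eq:UW}
\end{gather}
\end{proposition}

\begin{proof}
We first prove uniqueness in a stalk. Two adapted splittings differ by $(Y,-Y)$, where $\lb{Y}{\psi_\mu}$ is mixed for all $\mu$. The invariant and anti-invariant parts of $Y$ inherit this property, so we may treat them separately. If $Y$ is invariant, then $\lb{Y}{\psi_i}$ is both invariant and mixed, hence zero. Then $\lb{Y}{\psi_\alpha}$ is a mixed element commuting with all the $\psi_i$, so it is zero as well, and $Y=0$ by Lemma \ref{lem:rigid}. For anti-invariant $Y$, exchange the roles of $\psi_i$ and $\psi_\alpha$.

Now define $G_\pm$ by \eqref{eq:Gplus} and its analogue on the domain of a frame. Decomposing $Sf=\psi_{\cD f}$ and \eqref{eq:Gpsi} under $\sigma$ gives \eqref{eq:easy}. It also shows that $\lb{G_+}{\psi_b}$ is the anti-invariant part of $S\psi_b$. This part is mixed, with coefficients
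\[
\psi_{\alpha(0)}\psi_{i(0)}S\psi_b=-\la[b,e_i],e_\alpha\ra=\la[e_i,b],e_\alpha\ra.
\]
The same argument applies to $\lb{G_-}{\psi_a}$. The local splittings are therefore adapted, and they glue by uniqueness.
\end{proof}

\begin{remark}
Since $\sigma(S\psi_a)=(G_+-G_-)_{(0)}\psi_{a_+-a_-}$, the involution $\sigma$ is also independent of the frame. So the reflection defined by any generalized metric lifts to an automorphism of $\Och_E$. For Calabi--Yau manifolds, an automorphism of this kind appears in \cite{Hel09}.
\end{remark}

\subsection{The Ricci tensor as an operator product}

We now have all the ingredients for the main theorem.

\begin{theorem}\label{thm:main}
Let $E$ be a Courant algebroid with a generalized metric and a divergence, and let $G=G_++G_-$ be the adapted splitting of the associated supercurrent. Then
\begin{gather}
\lb{G_+}{G_-}=\lambda\,\widehat{\Ric^+}+(\lambda+T)\,\widehat{\Ric^-},\label{eq:main}\\
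G_{\pm(2)}G_\pm=\rk V_\pm-2\cR^\pm.\label{eq:central}
\end{gather}
The sections $G_+$ and $G_-$ commute if and only if $(V_+,\dv)$ is Ricci-flat. In this case $\cR^\pm$ are constant, and $G_\pm$ are Neveu--Schwarz vectors with central charges $c_\pm=\frac32\rk V_\pm-3\cR^\pm$.
\end{theorem}

\begin{proof}
We work in a stalk, and write $S_\pm=G_{\pm(0)}$.

\emph{Step 1: the form of the bracket.} We have $\sigma S_\pm\sigma=\pm S_\pm$ and $\sigma T\sigma=T$. Comparing $(S_++S_-)^2=T$ with its conjugate by $\sigma$, we obtain
\[
(G_{+(0)}G_-)_{(0)}=[S_+,S_-]=0.
\]
The element $G_{+(n)}G_-$ is anti-invariant of weight $2-n$. For $n\geq2$ it vanishes, because functions are invariant. For $n=1$ it is mixed. For $n=0$ it is the derivative of a mixed element, by Lemma \ref{lem:exact}. Hence there are tensors $r^\pm$ with
\[
\lb{G_+}{G_-}=\lambda\,\widehat{r^+}+(\lambda+T)\,\widehat{r^-}.
\]
The commutator formula now gives
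\[
[G_{+(1)},S_-]=\widehat{r^+}_{(0)},\qquad [G_{-(1)},S_+]=-\widehat{r^-}_{(0)}.
\]
By \eqref{eq:read}, for $a\in\Gamma(V_+)$ and $b\in\Gamma(V_-)$,
\begin{equation}\label{eq:rpm}
\begin{aligned}
r^+(a,b)&=-\psi_{b(0)}[G_{+(1)},S_-]\psi_a,\\
r^-(a,b)&=-\psi_{a(0)}[G_{-(1)},S_+]\psi_b.
\end{aligned}
\end{equation}

\emph{Step 2: identification of $r^\pm$.} By \eqref{eq:easy} and \eqref{eq:UW},
\[
\psi_{b(0)}[G_{+(1)},S_-]\psi_a=\psi_{b(0)}G_{+(1)}W_a+\pi(b)(\dv a).
\]
By \eqref{eq:UW} we also have $[G_{+(1)},\psi_{b(0)}]=(U_b)_{(1)}$. Since $[\,\cdot\,,a]_+$ is $C^\infty$-linear on $V_-$, we have $\psi_{b(0)}W_a=\psi_{[b,a]_+}$. Therefore
\[
\psi_{b(0)}G_{+(1)}W_a=(U_b)_{(1)}W_a-G_{+(1)}\psi_{[b,a]_+}=(U_b)_{(1)}W_a-\dv[b,a]_+.
\]
Finally, $(\psi_i\psi_\alpha)_{(1)}(\psi_\beta\psi_j)=\delta_{ij}\delta_{\alpha\beta}$ in $\cF$, so
\[
(U_b)_{(1)}W_a=\sum_{i,\alpha}\la[e_i,b],e_\alpha\ra\la[e_\alpha,a],e_i\ra=\tr_{V_+}[[\,\cdot\,,b]_-,a]_+.
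\]
Substituting in \eqref{eq:rpm} gives $r^+=\Ric^+$. Exchanging $V_+$ and $V_-$ exchanges $G_+$ and $G_-$, the two expressions in \eqref{eq:rpm}, and the two tensors in Definition \ref{def:ricci}. Hence $r^-=\Ric^-$, and \eqref{eq:main} is proved. Formula \eqref{eq:central} is Lemma \ref{lem:central}.

\emph{Step 3: the superconformal relations.} By \eqref{eq:main}, Ricci-flatness implies that $G_+$ and $G_-$ commute. Conversely, if they commute then $T\widehat{\Ric^-}=0$. So $\Ric^-=0$ by Lemma \ref{lem:rigid}, and then $\Ric^+=0$.

Assume now that they commute. Then $S_-G_+=0$, and so $G_{+(0)}G_+=SG_+$. The derivation $S_-$ also kills the function $k=G_{+(2)}G_+$. By \eqref{eq:easy}, this means that $\pi(b)(k)=0$ for all $b\in V_-$. Since $\pi(V_-)=TM$ and $M$ is connected, $k$ is constant. Lemma \ref{lem:NS} and \eqref{eq:central} give the assertion for $G_+$, and the one for $G_-$ follows by symmetry.
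\end{proof}

Combining this with Propositions \ref{prop:G} and \ref{prop:split} gives a classification. For a fixed generalized metric, the commuting adapted splittings of supercurrents are in bijection with the divergences that make the metric Ricci-flat.

\section{The half-twist of a string algebroid}\label{sec:twist}

\subsection{The BRST differential from the F-term condition}

Let $X$ be a complex manifold of dimension $n$, with underlying smooth manifold $M$. Let $g$ be a Hermitian metric with fundamental form $\omega$, and $A$ a connection on $P$, such that
\begin{equation}\label{eq:bianchi}
F_A^{0,2}=0,\qquad dd^c\omega+(F_A\wedge F_A)=0.
\end{equation}
Endow $E=E_{P,-d^c\omega,A}$ with the generalized metric \eqref{eq:Vg}. Write $V_+=\ell\oplus\overline\ell$, where $\ell$ and $\overline\ell$ lift $T^{1,0}$ and $T^{0,1}$. These subbundles are isotropic, and by \cite[\S3.3]{AAG} they satisfy the \emph{F-term condition}
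\[
[\ell,\ell]\subset\ell,\qquad[\overline\ell,\overline\ell]\subset\overline\ell.
\]
We use the frames of \cite[\S3.4]{AAG}. Given holomorphic coordinates $z_j$, let $\overline\epsilon_j\in\overline\ell$ be the lift of $\partial/\partial\overline z_j$, and let $\epsilon_j\in\ell$ be the dual frame. The anchor is injective on $\overline\ell$, so
\begin{equation}\label{eq:abelian}
[\overline\epsilon_j,\overline\epsilon_k]=0.
\end{equation}
In Section \ref{sec:local} we take the $e_i$ to be constant linear combinations of the $\epsilon_j$ and $\overline\epsilon_j$.

The quotient $\cE=\overline\ell^\perp/\overline\ell$ is a holomorphic Courant algebroid \cite{Gualtieri,GRT3}. Under the identification $\cE\cong V_-$, a section $q$ is holomorphic if $[\overline\epsilon_j,q]_-=0$ for all $j$. The bracket is $[q,q']_-$, the anchor is $\pi(q)^{1,0}$, and the differential of a holomorphic function $h$ is $(\cD h)_-$. Let $T_X^*$ denote the holomorphic cotangent bundle. Since $\overline\ell^\perp+T^*M=E$ and $\overline\ell^\perp\cap T^*M=T_X^*$, there is an exact sequence
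\begin{equation}\label{eq:sequence}
0\longrightarrow\overline\ell\longrightarrow E/T^*M\longrightarrow\cE/T_X^*\longrightarrow0.
\end{equation}
We denote by $\Och_\cE$ the sheaf defined as in Proposition \ref{prop:CDR} from holomorphic functions and holomorphic sections of $\cE$.

Set $\gc_j=\psi_{\epsilon_j}$, $\gb_j=\psi_{\overline\epsilon_j}$ and $\gj=\sum_j\gc_{j(-1)}\gb_j$. The derivation $\gj_{(0)}$ has eigenvalue $1$ on the $\gc_j$, $-1$ on the $\gb_j$, and $0$ on the $\psi_\alpha$ and on $\cB$. By \eqref{eq:tensor}, changing the frame of $\ell$ by a matrix $C$ adds $T\log\det C$ to $\gj$ (cf.\ \cite[\S4.4]{AAG}), and this does not affect the zero mode. So $\gj_{(0)}$ defines a global $\Z$-grading of $\Och_E$, which we call the \emph{degree}.

\begin{lemma}\label{lem:Q}
For any divergence, $G_-$ has degree $0$, and $S_+=Q+Q'$ with $Q$ and $Q'$ odd derivations of degrees $1$ and $-1$. They satisfy
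\begin{gather}
Q^2=0,\qquad[Q,S_-]=0,\qquad S_-^2=T-[Q,Q'],\label{eq:Qalg}\\
Qf=\sum_j\frac{\partial f}{\partial\overline z_j}\,\gc_j,\qquad Q\psi_q=\sum_j\gc_{j(-1)}\psi_{[\overline\epsilon_j,q]_-}\quad\text{for }q\in\Gamma(V_-).\label{eq:Qgen}
\end{gather}
\end{lemma}

\begin{proof}
In \eqref{eq:G}, the terms of odd degree make up $G_+$ and those of even degree make up $G_-$. The terms of degree $\pm2$ and $\pm3$ are cubic. Their coefficients lie in $\la[\ell,\ell],\ell\oplus V_-\ra$ or in $\la[\overline\ell,\overline\ell],\overline\ell\oplus V_-\ra$, so they vanish by the F-term condition. The identities \eqref{eq:Qalg} are the components of degrees $2$, $1$ and $0$ of $(Q+S_-+Q')^2=T$. The identities \eqref{eq:Qgen} are the components of degree one of \eqref{eq:easy} and \eqref{eq:UW}.
\end{proof}

\begin{remark}
Being the homogeneous components of $S$, the operators $Q$, $S_-$ and $Q'$ do not depend on the divergence. For a solution of the twisted Hull--Strominger system, the $N=2$ current $J$ of \cite[Theorem 1.1]{AAG} is locally $\sqrt{-1}\,\gj$ plus a total derivative. Hence $(SJ)_{(0)}=-\sqrt{-1}\,(Q-Q')$, and $Q$ is a BRST charge of that $N=2$ algebra.
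\end{remark}

\subsection{Cohomology}

The point of the next proof is that \eqref{eq:abelian} produces a free $bc$-$\beta\gamma$ system along the antiholomorphic directions.

\begin{theorem}\label{thm:twist}
Assume \eqref{eq:bianchi}. The cohomology sheaves $\cH^p$ of $(\Och_E,Q)$ vanish for $p\neq0$, and $(\cH^0,S_-)$ is isomorphic to $\Och_\cE$. Consequently,
\[
H^\bullet\big(\Gamma(M,\Och_E),Q\big)\cong H^\bullet(X,\Och_\cE)
\]
as SUSY vertex algebras. For a real divergence, $G_-$ is $Q$-closed if and only if $\Ric^-=0$. If $(V_+,\dv)$ is Ricci-flat, the class of $G_-$ is a global Neveu--Schwarz vector of $\Och_\cE$, with zero mode $S$ and central charge $c_-$.
\end{theorem}

\begin{proof}
By \eqref{eq:Qalg}, $S_-$ makes $\cH^0$ a sheaf of SUSY vertex algebras. By \eqref{eq:Qgen}, holomorphic functions $h$ and the fermions $\psi_q$ of holomorphic sections are $Q$-closed. Taking components of degree zero in Proposition \ref{prop:CDR}, we find
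\[
S_-h=\psi_{(\cD h)_-},\qquad\lb{S_-\psi_q}{h}=\pi(q)(h),\qquad\lb{S_-\psi_q}{\psi_{q'}}=\psi_{[q,q']_-}.
\]
The other defining relations do not involve $S$. Universality therefore gives a morphism $\Phi\colon\Och_\cE\to\cH^0$.

We now compute the cohomology of a stalk $\cA$. Set $\beta_j=Q\gb_j$, and note that $\gc_j=Q\overline z_j$. By \eqref{eq:abelian} we have $\lb{S\gb_j}{\gb_k}=0$, and the component of degree $-1$ of this equation is $\lb{\beta_j}{\gb_k}=0$. Applying $Q$ to it, to $\lb{\gb_j}{\gc_k}=\delta_{jk}$ and to $\lb{\gb_j}{\overline z_k}=0$, we obtain
\[
\lb{\beta_j}{\beta_k}=0,\qquad\lb{\beta_j}{\gc_k}=0,\qquad\lb{\beta_j}{\overline z_k}=\delta_{jk}.
\]
All brackets among $\gb_j,\gc_j,\beta_j,\overline z_j$ are thus constant, so their negative modes supercommute.

Choose a holomorphic frame $\{q_s\}$ of $\cE$ whose first $d$ members project to a frame of $\cE/T_X^*$. By \eqref{eq:sequence}, the $\overline\epsilon_j$ and $q_1,\dots,q_d$ project to a frame of $E/T^*M$. The differences $S\gb_j-\beta_j$ and $S\psi_{q_s}-S_-\psi_{q_s}$ have no component of degree zero, so they are quadratic in the fermions by \eqref{eq:weightone}. Hence Lemma \ref{lem:PBW} applies to the union of the two families
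\[
\text{(I)}\quad Tz_j,\ \ \psi_{q_s},\ \ S_-\psi_{q_1},\dots,S_-\psi_{q_d},\qquad\qquad\text{(II)}\quad T\overline z_j,\ \ \gb_j,\ \ \gc_j,\ \ \beta_j.
\]
Placing the modes of (I) on the left, we obtain
\[
\cA=\bigoplus_{\mathbf m}\mathbf m\,\cK.
\]
Here $\mathbf m$ runs over the ordered monomials in the negative modes of (I), each of which is injective on $\cK$, and $\cK$ is spanned by the monomials in the negative modes of (II) applied to functions. The elements of (I) are $Q$-closed of degree zero, so each $\mathbf m$ supercommutes with $Q$. By the same lemma,
\[
\cK\cong\C\big[\gb_{j(-k)},\,\beta_{j(-k)},\,\overline z_{j(-k-1)},\,\gc_{j(-k-1)}:k\geq1\big]\otimes\big(\Lambda[\gc_{j(-1)}]\otimes C^\infty_x\big).
\]
The first factor is a polynomial superalgebra, on which $Q$ acts by $\gb_{j(-k)}\mapsto\beta_{j(-k)}$ and $\overline z_{j(-k-1)}\mapsto\gc_{j(-k-1)}$. Its cohomology is $\C$. By \eqref{eq:Qgen}, the second factor is the stalk of the Dolbeault complex, whose cohomology is $\cO_{X,x}$. Therefore
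\begin{equation}\label{eq:Hbasis}
H^\bullet(\cA,Q)=\bigoplus_{\mathbf m}\mathbf m\,\cO_{X,x},
\end{equation}
which lies in degree zero. By the last assertion of Lemma \ref{lem:PBW}, every germ of $\Och_\cE$ is a sum $\sum\mathbf m\,h_{\mathbf m}$, with $S$ in place of $S_-$. The map $\Phi$ sends it to the same expression in \eqref{eq:Hbasis}, so $\Phi$ is bijective.

To pass to global sections, note that $Q$ preserves the weight minus half the degree. For each value of this quantity we get a complex of sheaves which is bounded below. Its terms are fine, since a partition of unity $\{\rho_\iota\}$ on $M$ gives sheaf endomorphisms $\rho_{\iota(-1)}$, supported in $\operatorname{supp}\rho_\iota$, whose sum is the identity. So global sections compute hypercohomology. Let $\tau_{\leq0}\Och_E$ consist of the sections of negative degree and the cocycles of degree zero. The maps $\Och_E\leftarrow\tau_{\leq0}\Och_E\to\cH^0$ are quasi-isomorphisms which respect $S_-$ and all the products. This gives the stated isomorphism.

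Finally, the component of degree one of \eqref{eq:main} at $\lambda=0$ is
\[
QG_-=T\sum_{j,\alpha}\Ric^-(\overline\epsilon_j,e_\alpha)\,\gc_j\psi_\alpha.
\]
By Lemma \ref{lem:rigid}, this vanishes if and only if $\Ric^-$ vanishes on $\overline\ell\otimes V_-$. For a real divergence, conjugation shows that this is equivalent to $\Ric^-=0$. The last assertion follows from Theorem \ref{thm:main}.
\end{proof}

The formula for $QG_-$ is an exact counterpart of the one-loop Ricci anomaly of the half-twisted model discussed in \cite{Witten}.

\section{Examples}\label{sec:examples}

\subsection{Ricci-flat metrics}

Let $(M,g)$ be a pseudo-Riemannian manifold of dimension $m$. Take $H=0$, the generalized metric \eqref{eq:Vg} and the divergence of $\mathrm{vol}_g$. In coordinates $\gamma^i$, put $b_i=\psi_{\partial_i}$, $c^i=S\gamma^i$ and $\beta_i=Sb_i$. The free-field supercurrent $\sum(\beta_ic^i+b_iT\gamma^i)$ corresponds to the coordinate density, so Proposition \ref{prop:G} gives
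\[
G=\sum_i(\beta_ic^i+b_i\,T\gamma^i)-TS\log\sqrt{|\det g|}.
\]
This is the Neveu--Schwarz vector of \cite{BHS}. Theorem \ref{thm:main} and Proposition \ref{prop:classical} now answer the question in the introduction.

\begin{corollary}\label{cor:riem}
The adapted splitting of the $N=1$ structure of $\Och_M$ consists of two commuting Neveu--Schwarz vectors if and only if $g$ is Ricci-flat. Both central charges are then $3m/2$.
\end{corollary}

This applies to the Riemannian Schwarzschild metric on $\R^2\times S^2$, which has holonomy $\mathrm{SO}(4)$, and to every vacuum spacetime. For holonomy $\mathrm{Spin}(7)$ it gives two commuting $N=1$ structures with $c=12$, as required by the conjecture in \cite{HelRev}. We do not consider the remaining generators in that conjecture.

\subsection{Solitons and torsion}

For a general exact Courant algebroid, the same two results give the following.

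\begin{corollary}
For a triple $(g,H,\phi)$ as in Proposition \ref{prop:classical}, the sections $G_\pm$ of $\Och_{E_H}$ commute if and only if \eqref{eq:einstein} holds, and then
\[
c_\pm=\tfrac32(m\pm\mathfrak s).
\]
In particular, they are commuting Neveu--Schwarz vectors with the critical central charges $c_+=c_-=15$ if and only if $m=10$ and the type II supergravity equations \eqref{eq:einstein} and $\mathfrak s=0$ hold.
\end{corollary}

For $H=0$, the solutions of \eqref{eq:einstein} are the steady gradient Ricci solitons, and $-\mathfrak s=R+4|d\phi|^2$ is Hamilton's conserved quantity. For the cigar $g=\kappa(dr^2+\tanh^2r\,d\theta^2)$ with $\phi=-\log\cosh r$, we find $c_\pm=3\mp6/\kappa$. The value $3+6/\kappa$ is the familiar central charge of the supersymmetric coset $\mathrm{SL}(2,\R)/\mathrm U(1)$.

Compact examples with torsion are given by the homogeneous, non-flat, Bismut Ricci-flat structures on $S^3\times S^2$ found by Podest\`a and Raffero \cite{PR}. Here $\phi=0$ and $R=\frac14|H|^2$, so $c_\pm=\frac{15}2\pm\frac14|H|^2$.

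\subsection{Quadratic Lie algebras}

Over a point, $E$ is a quadratic Lie algebra $\mathfrak g$. For $\dv=0$, Theorem \ref{thm:main} says that a non-degenerate subspace $V_+\subset\mathfrak g$ gives commuting sections exactly when
\[
\tr_{V_+}[[\,\cdot\,,b]_-,a]_+=0\qquad\text{for all }a\in V_+,\ b\in V_-.
\]
This holds when $V_+$ is a subalgebra, and we recover the supersymmetric coset construction \cite{KT,KS}. A more general ansatz in this algebraic setting is studied in \cite{GHKO}. As a check on \eqref{eq:central}, let $\mathfrak g$ be simple, with $\kappa$ times the normalized invariant form, and let $V_+=\mathfrak g$. Then $\sum c_{ijk}^2=-2h^\vee\dim\mathfrak g/\kappa$, and $c_+=(\frac32-h^\vee/\kappa)\dim\mathfrak g$ is the Kac--Todorov central charge.

\subsection{Heterotic backgrounds}

On a string algebroid with the divergence of $e^{-2\phi}\mathrm{vol}_g$, the conditions $\Ric^+=0$ and $\cR^+=0$ are the equations of motion of heterotic supergravity \cite{GF1,SV}. By Theorem \ref{thm:main}, they hold if and only if $G_\pm$ are commuting Neveu--Schwarz vectors with $c_+=3m/2$. The solution need not admit a Killing spinor.

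Solutions of the Hull--Strominger system on a threefold, with a Hermitian--Yang--Mills connection on the tangent bundle, satisfy these equations \cite{Ivanov}. For them we obtain a second superconformal sector $G_-$, in addition to the one constructed in \cite{AAG}. By Theorem \ref{thm:twist}, it survives the half-twist and gives an $N=1$ superconformal structure on $H^\bullet(X,\Och_\cE)$.

\appendix

\section{The central term}\label{app:central}

\begin{lemma}\label{lem:central}
For any generalized metric and divergence, $G_{\pm(2)}G_\pm=\rk V_\pm-2\cR^\pm$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $G_+$. For distinct indices, we have in $\cF$
\[
(\psi_\mu\psi_\nu)_{(1)}(\psi_\mu\psi_\nu)=-1,\qquad(\psi_\mu\psi_\nu\psi_\kappa)_{(2)}(\psi_\mu\psi_\nu\psi_\kappa)=-1.
\]
The product of weight zero of two monomials with different sets of indices vanishes. In a product of weight zero in $\cA$, only the terms of \eqref{eq:tensor} of weight zero in both factors contribute.

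Write \eqref{eq:Gplus} as $G_+=N-Tv$, where $v=\sum_iu_i\psi_i$ and $u_i=\dv e_i$. The rules above give
\[
N_{(2)}N=\sum_iB_{i(1)}B_i-\frac16\sum c_{ijk}^2-\frac12\sum c_{i\alpha\beta}^2.
\]
Applied to \eqref{eq:B}, together with \eqref{eq:derived}, they give
\[
1=(S\psi_i)_{(1)}S\psi_i=B_{i(1)}B_i-\frac12\sum_{\nu,\kappa}c_{i\nu\kappa}^2.
\]
Since $\sum c_{i\nu\kappa}^2=\sum c_{ijk}^2+2\sum c_{ij\alpha}^2+\sum c_{i\alpha\beta}^2$, it follows that
\[
N_{(2)}N=\rk V_++\frac13\sum c_{ijk}^2+\sum c_{ij\alpha}^2.
\]
The remaining products are
\begin{gather*}
N_{(2)}Tv=(Tv)_{(2)}N=2N_{(1)}v=2\sum_i\pi(e_i)(u_i),\\
(Tv)_{(2)}Tv=-2v_{(0)}v=-2\sum_iu_i^2.
\end{gather*}
Adding the contributions,
\[
G_{+(2)}G_+=\rk V_++\frac13\sum c_{ijk}^2+\sum c_{ij\alpha}^2-4\sum_i\pi(e_i)(u_i)-2\sum_iu_i^2,
\]
which is $\rk V_+-2\cR^+$.
\end{proof}

\section{Ordered monomials}\label{app:PBW}

The following form of the Poincar\'e--Birkhoff--Witt theorem is used only in Section \ref{sec:twist}. Let $E$ be a string algebroid and $\cA=\Och_{E,x}$. Near $x$, choose complex functions $y_i$ whose differentials form a frame of $T^*M$, a frame $a_\mu$ of $E$, and sections $v_s$ which project to a frame of $E/T^*M$. Let $w_s\in\cA$ differ from $S\psi_{v_s}$ by a sum of terms $\psi_{a(-1)}\psi_b$. Fix any total order on the operators
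\[
(Ty_i)_{(-k)},\qquad(\psi_{a_\mu})_{(-k)},\qquad(w_s)_{(-k)},\qquad k\geq1.
\]
An \emph{ordered monomial} is a product of these operators in the given order, with no odd factor repeated.

\begin{lemma}\label{lem:PBW}
Every element of $\cA$ is uniquely a finite sum $\sum\mathbf m\,f_{\mathbf m}$ of ordered monomials applied to germs of functions. The existence of such an expression also holds for $\Och_\cE$, with holomorphic functions and frames.
\end{lemma}

\begin{proof}
Give $f$, $\psi_a$ and $S\psi_a$ the orders $0$, $1$ and $3$. Filter $\cA$ by the total order of products of their negative modes applied to the vacuum. By Proposition \ref{prop:CDR} and \eqref{eq:derived}, the supercommutator of two modes has smaller order than their product. Hence every mode of a generator raises the filtration by at most its order, and $\gr\cA$ is a supercommutative algebra with derivation $T$. In it, the mode $v_{(-k-1)}$ acts as multiplication by $T^kv/k!$, and $w_s$ has the same class as $S\psi_{v_s}$.

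In $\gr\cA$ we have $\psi_{fa}=f\psi_a$ and $S\psi_{fa}=fS\psi_a$. The class of $S\psi_{\cD f}=Tf$ in order $3$ is zero. Also $Tf=\sum f_i\,Ty_i$ when $df=\sum f_i\,dy_i$, as one sees by applying $S$ to $Sf=\sum f_i\,Sy_i$ and using $d^2f=0$. So $\gr\cA$ is generated over $C_x^\infty$ by
\begin{equation}\label{eq:variables}
T^{k+1}y_i,\qquad T^k\psi_{a_\mu},\qquad T^kS\psi_{v_s},\qquad k\geq0.
\end{equation}
This proves existence, and the same argument works in the holomorphic case.

Uniqueness is equivalent to the statement that \eqref{eq:variables} are free generators of a polynomial superalgebra. A change of $y_i$, $a_\mu$ and $v_s$ replaces the generators with a given $k$ by invertible $C_x^\infty$-linear combinations of them, plus polynomials in the generators with smaller $k$. It therefore suffices to prove uniqueness for one choice.

Over a ball, $E$ is isomorphic to the string algebroid with trivial bundle, trivial connection and $H=0$, by \cite[Proposition A.6]{GRT2} and the Poincar\'e lemma. Choose coordinates, their coordinate frames and a basis of $\mathfrak k$. The relations of Proposition \ref{prop:CDR} then hold in the tensor product of the smooth $bc$-$\beta\gamma$ system \cite{MSV,LL} with the universal superaffine vertex algebra of $\mathfrak k$, so $\cA$ maps to this tensor product. There the expansion in ordered monomials is unique, by the construction of the first factor and the usual Poincar\'e--Birkhoff--Witt theorem for the second. Hence it is unique in $\cA$.
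\end{proof}

\end{document}
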